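\documentclass[10pt]{elsarticle}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem*{remk}{Remark}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem} [thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ho}{\dot{H}^1_0}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{frontmatter}
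\title{Soliton resolution for the focusing energy-critical inhomogeneous nonlinear Schr\"{o}dinger equation with radial data and $b$ close to $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the soliton resolution conjecture for radial solutions of the focusing energy-critical inhomogeneous nonlinear Schr\"{o}dinger equation (INLS) $iu_t+\Delta u=-|x|^{-b}|u|^{4-2b}u$ in $\mathbb{R}\times\mathbb{R}^3$, for every $b$ in an interval $b_0<b<2$.
The radial data in $\dot{H}^1(\mathbb{R}^3)$ is arbitrary, and no a priori bound is assumed.
Either the $\dot{H}^1$ norm tends to infinity in finite time, or the solution decomposes, for all times near the end of its lifespan, into radiation and at most one modulated ground state.
In particular, all global radial solutions are bounded, and there are no radial breathers.
The main step is a spacetime bound for the oscillation of the solution in time, which replaces the virial control of $u_t$ available for wave equations.
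\end{abstract}
\end{frontmatter}


\section{Introduction} \label{Section:1}

Let $0<b<2$ and $k=4-2b$. This paper is about the long-time behavior of radial solutions to the focusing energy-critical inhomogeneous nonlinear Schr\"{o}dinger equation (INLS) in three dimensions,
\begin{equation} \label{inls}
\left\{
\begin{aligned}
&iu_t + \Delta u = -|x|^{-b}|u|^{k}u \\
&u(0) = \phi \in \dot{H}^1(\R^3).
\end{aligned}
\right.
\end{equation}

We first fix the terminology. A \emph{solution} is a radial function $u\in C_t(I,\dot H^1_x(\R^3))$ satisfying \eqref{inls} in the sense of distributions. Every radial $\phi$ has a unique solution with a maximal forward \emph{lifespan} $[0,T_+)$; see Theorem \ref{thrm:lwp} for the range of $b$ used here. The \emph{energy}
\[
E[u(t)] := \int_{\R^3} \frac12|\nabla u(t,x)|^2-\frac{1}{k+2}|x|^{-b}|u(t,x)|^{k+2}\,dx
\]
is conserved, and it is invariant under the \emph{scaling} $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$. The nonzero radial stationary solutions are the \emph{bubbles} $e^{i\theta}W_\lambda$, where $W$ is the \emph{ground state}
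\[
W(x)=(3-b)^{1/k}\big(1+|x|^{2-b}\big)^{-\frac{1}{2-b}},\qquad W_\lambda(x)=\lambda^{-1/2}W(x/\lambda).
\]
The \emph{soliton resolution conjecture} predicts that a solution which stays bounded in $\dot H^1$ is asymptotically a sum of decoupled bubbles and a radiation term.

For $b=0$, \eqref{inls} is the quintic NLS. Its radial dynamics were described below the energy $E[W]$ by Kenig and Merle \cite{KM}, at this energy by Duyckaerts and Merle \cite{DM}, and slightly above it by Nakanishi and Roy \cite{NR}. Ortoleva and Perelman \cite{OP} constructed global solutions containing a bubble which slowly concentrates or spreads.
For large data, Tao \cite{Tao04} and Liu and Soffer \cite{LS} showed for various Schr\"odinger equations that a bounded global radial solution is a free wave plus a weakly localized part. These results do not identify the localized part, which might for instance be a breather.
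Full resolution has been obtained for Schr\"odinger equations with an integrable or self-dual structure; see \cite{BJM}, \cite{KKO}, and \cite{KK}.

Much more is known for the radial energy-critical wave equation. Duyckaerts, Kenig, and Merle \cite{DKM13} classified all solutions in dimension three, and the resolution of bounded solutions in higher dimensions was proved in \cite{DKM23} and \cite{JL}. Shen \cite{Shen} showed that at most one bubble occurs in dimension three. This theory rests on the finite speed of propagation, on exterior energy estimates, and on a virial identity which controls $\|u_t\|_{L^2}$. None of these is available for \eqref{inls}.

For $b>0$, the energy-critical theory has been developed in dimensions $n\geq3$ with $b<\min(2,n/2)$. Park \cite{Park1} proved radial scattering in the defocusing case for most of this range, combining the method of Tao \cite{Tao05} with the local theory of Aloui and Tayachi \cite{AT}. The restrictions were removed in \cite{Park2} and \cite{YZL}. In the focusing case, scattering below the ground state was proved in \cite{CHL}, \cite{CL}, \cite{GM}, \cite{GX}, and \cite{Park2}, and solutions at the threshold energy were studied in \cite{LYZ} and \cite{CFM}. These focusing results do not go beyond the ground state level.

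We prove the following two theorems for data of any size. The first is an estimate on a compact time interval. It depends only on the size of the solution at the two endpoints, and not on the length of the interval. The second is the resulting classification, a Schr\"odinger counterpart of \cite{DKM13} and \cite{Shen}.

\begin{thrm} \label{thrm:main}
There is an absolute constant $b_0\in(3/2,2)$ with the following property. Let $b_0<b<2$, let $u$ be a radial solution of \eqref{inls} on a compact interval $J=[t_1,t_2]$, and put $M_0=\|u(t_1)\|_{\dot H^1}+\|u(t_2)\|_{\dot H^1}$. Then
\[
\sup_{t\in J}\|u(t)\|_{\dot H^1}
+\bigg(\int_{\R^3}\iint_{\substack{t,t'\in J\\ |t-t'|\leq|x|^2}}\frac{|u(t,x)-u(t',x)|^2}{|x|^6}\,dt\,dt'\,dx\bigg)^{1/2}
\leq C_b\,(M_0+M_0^2).
\]
\end{thrm}

\begin{thrm}[Soliton resolution] \label{thrm:resolution}
Let $b_0<b<2$, let $\phi\in\dot H^1(\R^3)$ be radial, and let $u$ be the solution of \eqref{inls} on $[0,T_+)$. Then one of the following holds as $t\to T_+$, where $o(1)$ denotes convergence to zero in $\dot H^1(\R^3)$.
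\begin{itemize}
\item[(i)] $T_+=\infty$, and $u(t)=e^{it\Delta}U_++o(1)$ for some $U_+\in\dot H^1$.
\item[(ii)] $T_+=\infty$, and there are $U_+\in\dot H^1$, $\theta(t)\in\R$, and $\lambda(t)>0$ such that
\[
u(t)=e^{it\Delta}U_++e^{i\theta(t)}W_{\lambda(t)}+o(1),\qquad \lambda(t)/\sqrt t\to0.
\]
\item[(iii)] $T_+<\infty$, and there are $U_*\in\dot H^1$, $\theta(t)\in\R$, and $\lambda(t)>0$ such that
\[
u(t)=U_*+e^{i\theta(t)}W_{\lambda(t)}+o(1),\qquad \lambda(t)/\sqrt{T_+-t}\to0.
\]
\item[(iv)] $T_+<\infty$, and $\|u(t)\|_{\dot H^1}\to\infty$.
\end{itemize}
\end{thrm}

\begin{remk}
The constant $b_0$ does not depend on the solution. Thus, for each fixed $b\in(b_0,2)$, Theorem \ref{thrm:resolution} describes every radial solution of finite energy. It excludes growth of the $\dot H^1$ norm in infinite time, as well as oscillation of this norm between bounded and unbounded values. Theorem \ref{thrm:main} shows directly that a radial solution which is periodic in time, even modulo phase, is stationary.
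\end{remk}

We are not aware of an earlier large-data classification in the literature for a non-integrable focusing Schr\"odinger equation with a pure power nonlinearity. The price is the restriction on $b$. The constant $b_0$ comes from a compactness argument and is not explicit. The range $0\leq b\leq b_0$, non-radial data, and higher dimensions are not covered, and we do not construct examples of (iii). Since $b>3/2$ lies outside the range of the works above, we also supply the local theory.

Throughout, $0<k\leq1$. The notation $A\lesssim B$ means $A\leq CB$ with a constant independent of $k$ and of the functions involved, unless stated otherwise. Other dependences are shown by subscripts.

We now outline the proof. We work with $f=ru$ on the half-line and take the Fourier transform in time. At radius $r$, we split $f=v+z$, where $v$ contains the time frequencies $|\tau|\lesssim N^2/r^2$ for a large constant $N$. The goal is to show that $v_t$ is square integrable in spacetime. Once this is known, $z$ scatters and $v(t)$ is asymptotically stationary, so an elliptic argument finishes the proof. The bound for $v_t$ comes from two opposite inequalities.
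\begin{itemize}
\item Integrating the equation inward from $r=\infty$ bounds $\|rv_{tr}\|_{L^2}$ by a weighted $L^2$ norm of $v_t$ and the energy of the radiation.
\item Conversely, this weighted norm of $v_t$ is at most a \emph{small} multiple of $\|rv_{tr}\|_{L^2}$, up to the error in the equation for $v$.
\end{itemize}

The second inequality, Proposition \ref{prop:key}, is the heart of the paper. The nonlinear potential is $r^{-2}|r^{1/2}u|^k$. For small $k$, it is close to an inverse-square potential wherever $r^{1/2}|u|$ varies by a bounded factor. A sequence of counterexamples therefore converges to a solution of a linear equation on $r>0$, whose time spectrum lies in a half-line. We know nothing about the nonlinear dynamics near $r=0$, except that they respect the phase and scaling symmetries. This gives two quadratic boundary conditions for the limit, and the uniqueness theorem for Hardy spaces then forces it to be stationary. Amplitudes too large for this argument are handled by a Morawetz inequality with a decreasing weight, for which the focusing sign is favorable.


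\section{Local Well-posedness and Other Basic Estimates} \label{Section:2}

\subsection{Definitions and Linear Estimates} \label{Subsection:2.1}

Let $\HH=\R_t\times(0,\infty)_r$. With $r=|x|$ and $f=ru$, the equation \eqref{inls} becomes
\begin{equation} \label{half}
if_t+f_{rr}+F(f)=0,\qquad F(f):=r^{-2}\,|r^{-1/2}f|^k f.
\end{equation}
The energy space becomes $\Ho=\{f: f(0)=0,\ f_r\in L^2(0,\infty)\}$, with dual $\dot H^{-1}$. We ignore factors of $4\pi$, and $\|\cdot\|$ denotes the $L^2$ norm in all the free variables. We have
\[
|f(r)|\leq r^{1/2}\|f_r\|_{L^2(0,r)},\qquad \|f/r\|\leq2\|f_r\|,\qquad \|g\|_{\dot H^{-1}}\leq2\|rg\|,
\]
and $f(r)=o(r^{1/2})$ as $r\to0$ or $r\to\infty$. Moreover,
\begin{equation} \label{lip}
|F(f)-F(g)|\lesssim r^{-2}\big(r^{-1/2}\max(|f|,|g|)\big)^k|f-g|.
\end{equation}

A hat always denotes the Fourier transform in time, $\hat f(\tau,r)=(2\pi)^{-1/2}\int e^{it\tau}f(t,r)\,dt$, so that $i\partial_t$ corresponds to $\tau$. The \emph{spectrum} of a function of $t$ is the support of its transform. We write
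\[
\kappa=|\tau|^{1/2},\qquad q=r^2|\tau|,\qquad \delta_hf(t,r)=f(t+h,r)-f(t,r).
\]

\begin{defn}
For functions on $\HH$ we define, with integration over $\tau\neq0$ and $r>0$,
\[
\|f\|_{Z^\sigma}=\|r^{-2}q^\sigma\hat f\|,\qquad
\|f\|_{X}=\|r^{-2}\min(q,q^{2/3})\hat f\|,\qquad
\|G\|_{Y^\sigma}=\|q^\sigma\hat G\|.
\]
The first two are seminorms which vanish on stationary functions. For $0<\sigma<1/2$, $Y^\sigma$ is the Hilbert space $L^2(r^{4\sigma}dr;\dot H^\sigma(\R))$, in which $C_c^\infty(\HH)$ is dense.
\end{defn}

We use three standard facts about functions of one variable. First, $\|g\|_{\dot H^\sigma}^2=c_\sigma\int\|\delta_hg\|^2|h|^{-1-2\sigma}dh$ for $0<\sigma<1$. Second, for $0<\sigma<1/2$, multiplication by the indicator $\one_I$ of an interval is bounded on $\dot H^\sigma(\R)$ uniformly in $I$, and it tends strongly to zero as $|I|\to0$. Third, if $g$ is supported in $I$ and $0<\sigma'<\sigma<1/2$, then $\|g\|_{\dot H^{\sigma'}}\lesssim|I|^{\sigma-\sigma'}\|g\|_{\dot H^\sigma}$.

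Let $S(t)=e^{it\partial_r^2}$ be the Dirichlet propagator, and let $\cD G(t)=i\int_{-\infty}^tS(t-t')G(t')\,dt'$. Part (ii) below is the smoothing estimate of Kato and Yajima \cite{KY}.

\begin{lem} \label{lem:linear}
Let $1/4<\sigma'\leq\sigma<3/4$ with $\sigma'<1/2$. For $f_-\in\Ho$ and $G\in Y^{\sigma'}$, let $f=S(t)f_-+\cD G$, so that $if_t+f_{rr}+G=0$.
\begin{itemize}
\item[(i)] We have $f\in C(\R,\Ho)$, the limit $f_+=\lim_{t\to\infty}S(-t)f(t)$ exists in $\Ho$, and
\[
\|f\|_{L^\infty_t\Ho}+\|f\|_{Z^\sigma}\lesssim_{\sigma,\sigma'}\|f_-\|_{\Ho}+\|G\|_{Y^{\sigma'}}.
\]
Conversely, every $f$ with $\|f\|_{Z^\sigma}<\infty$ and $f(\cdot,r)\in L^2(\R)$ for a.e.\ $r$ which solves $if_t+f_{rr}+G=0$ on $\HH$ has this form.
\item[(ii)] $\|r^{-1}\cD G\|\lesssim\min(\|rG\|,\|G\|_{L^1_tL^2_r})$, for any $G$ for which the right side is finite.
\item[(iii)] There is a function $\alpha$ with $\|\alpha\|_{L^2(0,\infty)}\lesssim\|f_-\|_{\Ho}+\|f_+\|_{\Ho}$ such that
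\[
|\hat f_r(\tau,r)|+\kappa|\hat f(\tau,r)|\lesssim\frac{\alpha(\kappa)}{\kappa}+\int_{r/2}^\infty|\hat G(\tau,r')|\,dr'+\kappa e^{-\kappa r/2}|\hat f(\tau,r/2)|.
\]
\item[(iv)] If $G=0$, then $\iint_{|t|\leq2r^2}\big(r^{-2}|f_r|^2+r^{-4}|f|^2\big)\,dt\,dr\lesssim\|f_-\|_{\Ho}^2$.
\end{itemize}
\end{lem}

\begin{proof}
Write $S(t)f_\pm=\int_0^\infty e^{-it\xi^2}\xi^{-1}\sin(\xi r)\alpha_\pm(\xi)\,d\xi$, so that $\|\alpha_\pm\|=c\|f_\pm\|_{\Ho}$. The time transform of $S(t)f_-$ is $c\one_{\tau>0}\tau^{-1}\alpha_-(\kappa)\sin\kappa r$. Integrating first in $r$, we get
\begin{equation} \label{free}
\|S(t)f_-\|_{Z^\sigma}=c_\sigma\|f_-\|_{\Ho},\qquad\|r^{-1}S(t)f_-\|=c\|f_-\|_{L^2}.
\end{equation}
For (iv), split the integral at $\xi=1/r$ and use Plancherel's theorem in $t$ on the high frequencies. This gives the bound
\[
\int_0^\infty\Big[r^{-2}\int_{1/r}^\infty\frac{|\alpha_-|^2}{\xi}\,d\xi+\Big(\int_0^{1/r}|\alpha_-|\,d\xi\Big)^2\Big]dr\lesssim\|\alpha_-\|^2
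\]
by Hardy's inequality.

For the Duhamel term, we may assume $G\in C_c^\infty(\HH)$. We have
\begin{equation} \label{alpha}
\alpha_+(\xi)-\alpha_-(\xi)=c\,\xi\int_0^\infty\sin(\xi r)\hat G(\xi^2,r)\,dr.
\end{equation}
By the Cauchy--Schwarz inequality, its $L^2$ norm is $O(\|G\|_{Y^{\sigma'}})$. Applying this to $\one_{(-\infty,t)}G$ gives the $L^\infty_t\Ho$ bound. Continuity and the existence of $f_+$ follow by density.

Next, $\widehat{\cD G}(\tau,r)=\int R_\tau(r,r')\hat G(\tau,r')\,dr'$, where, with $\sqrt\tau=i\kappa$ for $\tau<0$,
\[
R_\tau(r,r')=\frac{\sin(\sqrt\tau\min(r,r'))\,e^{i\sqrt\tau\max(r,r')}}{\sqrt\tau},\qquad|R_\tau|\leq\min(r,r',\kappa^{-1}).
\]
After scaling to $\kappa=1$, the $Z^\sigma$ bound reduces to the $L^2$ boundedness of the kernel $r^{-a}\min(r,r',1)r'^{-2\sigma'}$, where $a=2-2\sigma\in(1/2,3/2)$. Outside $(0,1)^2$ this kernel is Hilbert--Schmidt. On $(0,1)^2$ it is dominated by $r^{-a}\min(r,r')r'^{a-2}$, which is bounded on $L^2(0,\infty)$ by Hardy's inequalities. The last kernel with $a=1$ gives the first bound in (ii), and \eqref{free} gives the second.

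For $\tau>0$, the formula for $R_\tau$ can be rewritten as
\[
\widehat{\cD G}=\frac{e^{i\kappa r}}{\kappa}\int_0^\infty\sin(\kappa r')\hat G\,dr'-\int_r^\infty\frac{\sin\kappa(r'-r)}{\kappa}\hat G\,dr'.
\]
With \eqref{alpha}, this proves (iii) for $\alpha=|\alpha_-|+|\alpha_+|$. For $\tau<0$, solve $\hat f_{rr}-\kappa^2\hat f=-\hat G$ on $(r/2,\infty)$ with the boundary value $\hat f(\tau,r/2)$. The Green function is $O(\kappa^{-1})$ and its derivative is $O(1)$, so (iii) follows again.

For the converse in (i), the transform of $f-\cD G$ solves $h''+\tau h=0$ with $r^{-a}h\in L^2$ for a.e.\ $\tau$. It therefore vanishes for $\tau<0$ and is a multiple of $\sin\kappa r$ for $\tau>0$. By \eqref{free}, $f-\cD G$ differs from a free wave with data in $\Ho$ by a function with spectrum in $\{0\}$. This function lies in $L^2+C_0$ in time, so it vanishes.
\end{proof}

\subsection{Local Well-posedness} \label{Subsection:2.2}

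As in Kato \cite{Kato} and Pecher \cite{Pecher}, we measure regularity in time. In this way the singular coefficient is never differentiated.

\begin{thrm} \label{thrm:lwp}
Every $f_0\in\Ho$ has a unique maximal solution $f\in C([0,T_+),\Ho)$ of \eqref{half}. Its energy is conserved, and $\one_JF(f)\in Y^{1/3}$ for every compact interval $J\subset[0,T_+)$. If $T_+<\infty$, then $f(t)$ has no strong limit in $\Ho$ as $t\to T_+$.
\end{thrm}

\begin{proof}
Fix $\delta>0$ with $\delta^k$ small, and then $\rho>0$ with $\|f_0'\|_{L^2(0,\rho)}\leq\delta$. For $I=[0,T]$, consider the set of functions with
\[
\|f-S(t)f_0\|_{L^\infty(I,\Ho)}\leq\delta,\qquad\|\one_If\|_{Z^{1/3}}\leq\delta.
\]
It is complete for the metric $d(f,g)=\|\one_I(f-g)/r\|$. For small $T$, we have $\|\one_IS(t)f_0\|_{Z^{1/3}}\leq\delta/2$, and the elements of the set satisfy $|f|\leq3\delta r^{1/2}$ for $r\leq\rho$. By \eqref{lip} and the three facts above,
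\begin{align*}
\|\one_I\one_{r\leq\rho}F(f)\|_{Y^{1/3}}&\lesssim\delta^{1+k},&
\|\one_I\one_{r>\rho}F(f)\|_{Y^{3/10}}&\leq C_{f_0,\rho}T^{1/30},\\
\|r\one_I\one_{r\leq\rho}(F(f)-F(g))\|&\lesssim\delta^kd(f,g),&
\|\one_I\one_{r>\rho}(F(f)-F(g))\|_{L^1_tL^2_r}&\leq C_{f_0,\rho}T^{1/2}d(f,g).
\end{align*}
By Lemma \ref{lem:linear}, the map $f\mapsto S(t)f_0+\cD(\one_IF(f))$ is a contraction for small $T$. The second line of estimates applies, on a short interval, to any two solutions in $C_t\Ho$ with the same data. This gives uniqueness. The assertions about $\one_JF(f)$ and $T_+$ follow from the local construction, applied in both time directions.

It remains to prove the conservation of energy. Extend $f|_J$ to $\R$ by the free flow. Lemma \ref{lem:linear} gives $\|f\|_{Z^{1/2}}<\infty$, and hence $\|\delta_hf/r\|=o(|h|^{1/2})$. Let a superscript $\epsilon$ denote mollification in time. In the interior of $J$,
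\[
\frac{d}{dt}E[f^\epsilon]=\Re\int\big(F(f)^\epsilon-F(f^\epsilon)\big)\overline{f_t^\epsilon}\,dr.
\]
Since $\|r(F(f)^\epsilon-F(f^\epsilon))\|=o(\epsilon^{1/2})$ and $\|f^\epsilon_t/r\|=o(\epsilon^{-1/2})$, the right side tends to zero in $L^1_t$.
\end{proof}

\subsection{Estimates at a Fixed Time} \label{Subsection:2.3}

For a function $v(r)$, put $s=\log r$ and $\psi=r^{-1/2}v$, and define
\[
\cE=|\psi_s|^2+\frac14|\psi|^2+\frac{2}{k+2}|\psi|^{k+2},\qquad
\cH=\cE-\frac12|\psi|^2,\qquad
\cJ=\Im(\bar\psi\psi_s)=\Im(\bar vv_r).
\]
The quantities $\cH$ and $\cJ$ are the fluxes associated with the scaling and phase symmetries.

\begin{lem} \label{lem:ode}
Suppose that $v_{rr}+F(v)=g$ on $(0,\infty)$, that $v_r,v/r\in L^2(0,1)$, and that $\Gamma(r):=\int_0^r|g|$ is finite. Then for $0<r\leq R$,
\begin{gather}
\sqrt{r\cE(r)}\leq\sqrt{R\cE(R)}+R\,\Gamma(R),\qquad\sqrt{\cE(R)/R}\leq\sqrt{\cE(r)/r}+\Gamma(R), \label{ode1}\\
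|\cH(r)|+|\cJ(r)|\lesssim\big(\sqrt{R\cE(R)}+R\,\Gamma(R)\big)\Gamma(r), \label{ode2}\\
\cE(R)\lesssim1+R\,\Gamma(R)^2. \label{ode3}
\end{gather}
\end{lem}

\begin{proof}
The equation reads $\psi_{ss}-\frac14\psi+|\psi|^k\psi=r^{3/2}g$. Hence
\[
\cH_s=2r^{3/2}\Re(\bar\psi_sg),\qquad\cJ_s=r^{3/2}\Im(\bar\psi g),\qquad|\cE_s|\leq\cE+2r^{3/2}|g|\sqrt{\cE}.
\]
The last inequality gives \eqref{ode1}. The first two give $|\cH_r|+|\cJ_r|\lesssim\sqrt{r\cE}\,|g|$. Since $\cE\to0$ along a sequence $r\to0$, we obtain \eqref{ode2} by integration. Finally, $\frac12|\psi|^2\leq\frac6{11}\cE$ when $|\psi|\geq1$, so $\cE\lesssim1+|\cH|$. Together with \eqref{ode2} for $r=R$, this gives \eqref{ode3}.
\end{proof}

If $g=0$, then $\cH=\cJ=0$. Integrating these two equations shows that the nonzero stationary solutions in $\Ho$ are exactly $e^{i\theta}Q_\lambda$, where $Q_\lambda=rW_\lambda$ and $Q=Q_1$. The next lemma is the radial form of the global compactness result of Struwe \cite{Struwe}.

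\begin{lem} \label{lem:PS}
Let $w_n$ be bounded in $\Ho$ with $w_n''+F(w_n)\to0$ in $\dot H^{-1}$. Then, along a subsequence,
\[
w_n=\sum_{j=1}^me^{i\theta_j}Q_{\lambda_{j,n}}+o(1)\quad\text{in }\Ho
\]
for some $m\geq0$, where $\lambda_{j,n}/\lambda_{j+1,n}\to0$. In particular, $\|w_n\|_{\Ho}^2\to m\|Q\|_{\Ho}^2$.
\end{lem}

\begin{proof}
By \eqref{lip} and dominated convergence,
\begin{equation} \label{BL}
\big\|r\big(F(h+h_n)-F(h)-F(h_n)\big)\big\|\to0\quad\text{if $h\in\Ho$ and $h_n\rightharpoonup0$ in $\Ho$.}
\end{equation}
If $\sup_rr^{-1/2}|w_n|\to0$, pairing the equation with $w_n$ gives $w_n\to0$. Otherwise, a rescaled subsequence has a nonzero weak limit, which is stationary and hence a bubble. By \eqref{BL}, subtracting this bubble preserves the hypotheses. It lowers the squared norm by $\|Q\|_{\Ho}^2+o(1)$, so the process stops after finitely many steps. The scales separate because each remainder tends weakly to zero at all the earlier scales.
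\end{proof}

\subsection{Morawetz Inequality with a Decreasing Weight} \label{Subsection:2.4}

Let $e=iv_t+v_{rr}+F(v)$, and let $\zeta(t,r)$ be a real weight vanishing near $r=0$. Pairing the equation with $2\zeta v_r+\zeta_rv$ gives the Morawetz identity
\begin{equation} \label{mor}
\begin{aligned}
\frac{d}{dt}\int\zeta\cJ\,dr=\int\Big[&\zeta_t\cJ+2\zeta_r|v_r|^2-\frac12\zeta_{rrr}|v|^2-\frac{kr\zeta_r+(k+4)\zeta}{(k+2)r}\,\bar vF(v)\\
&+\Re\big(\bar e\,(2\zeta v_r+\zeta_rv)\big)\Big]dr.
\end{aligned}
\end{equation}

\begin{defn}
A continuous function $v$ on $\HH$ is \emph{admissible} if $r^{-1/2}v$ is bounded, $v_r$ and $v/r$ are square integrable on bounded subsets of $\HH$, and $v_t$, $rv_{tr}$, and the \emph{error} $e=iv_t+v_{rr}+F(v)$ belong to $L^2(\HH)$. We also set
\[
B=[-1,1]\times[1,2],\qquad\Theta(t,r)=\frac{r^{1/2}}{(1+r^2+|t|)^{3/2}},\qquad\|h\|_\Theta=\|\Theta^{1/2}h\|.
\]
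\end{defn}

For admissible $v$, Lemma \ref{lem:ode} applies at almost every time with $g=e-iv_t$. By the Cauchy--Schwarz inequality,
\begin{equation} \label{Gamma}
\int_\R\langle t\rangle^{-3/2}\,\Gamma(t,r)^2\,dt\lesssim r^{1/2}\big(\|v_t\|_\Theta^2+\|e\|_\Theta^2\big)\qquad(0<r\leq2).
\end{equation}

\begin{lem} \label{lem:morawetz}
If $k$ is small enough, then for every admissible $v$ and $0<\rho\leq1/2$,
\[
\iint_B|v|^2+|v_r|^2\lesssim\rho^{-1}+\rho^{1/2}\|v_t\|_\Theta^2+\rho^{-1/2}\|e\|_\Theta^2.
\]
\end{lem}

\begin{proof}
For a small constant $c>0$, let
\[
\zeta_0(t,r)=\int_0^1\xi^9e^{-\xi r-c\xi^2|t|}\,d\xi,\qquad\ell=1+r+\sqrt{c|t|}.
\]
Uniformly in $c$, we have $|\partial_r^j\zeta_0|\sim\ell^{-10-j}$ for $0\leq j\leq3$ and $|\partial_t\zeta_0|\lesssim c\,\ell^{-12}$. Take $\zeta=\chi(r/\rho)\zeta_0$, where $\chi$ increases smoothly from $0$ on $(0,1]$ to $1$ on $[2,\infty)$. By \eqref{ode3}, $\cE(t,r)\lesssim1+r^2\|g(t)\|^2$. Thus $\zeta\cJ$ and all the terms on the right of \eqref{mor} are integrable on $\HH$, and the integral of the right side over $t\in\R$ vanishes.

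Since $r|\partial_r\zeta_0|\lesssim\zeta_0$, we have $kr\zeta_r+(k+4)\zeta\geq0$ for small $k$, and the nonlinear term can be dropped. After one integration by parts, we obtain
\[
\iint-2\zeta_r|v_r|^2-\zeta_{rr}\partial_r|v|^2-\frac12\zeta_{rrr}|v|^2\leq\iint|\zeta_t||v||v_r|+|e|\,|2\zeta v_r+\zeta_rv|.
\]
On the left, the terms without derivatives of $\chi$ add up to
\[
2\chi\int_0^1\xi^{10}e^{-\xi r-c\xi^2|t|}\Big|v_r-\frac\xi2v\Big|^2d\xi\gtrsim\chi\,\ell^{-11}\big(|v_r|^2+\ell^{-2}|v|^2\big),
\]
as we see by restricting to $\xi\leq1/\ell$. We fix $c$ so that this absorbs the $\zeta_t$ term, and we apply Young's inequality to the terms with $e$. The derivatives of $\chi$ are supported in $\rho\leq r\leq2\rho$, where $|v_r|^2+\rho^{-2}|v|^2\lesssim\rho^{-1}\cE$. Therefore
\[
\iint_B|v|^2+|v_r|^2\lesssim\rho^{-2}\int_\R\int_\rho^{2\rho}\langle t\rangle^{-2}\cE\,dr\,dt+\iint_{r\geq\rho}\ell^{-9}|e|^2.
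\]
We conclude by \eqref{ode3} and \eqref{Gamma}.
\end{proof}

\subsection{Local Mass Conservation and the Virial Estimate} \label{Subsection:2.5}

Let $\chi_R$ be a smooth cutoff at scale $R$, equal to $1$ on $[0,R]$ and supported in $[0,2R]$. As in \cite{Tao05} and \cite{Park1}, every solution satisfies
\begin{equation} \label{mass}
\big|\partial_t\|\chi_Rf(t)\|\big|\lesssim R^{-1}\|f(t)\|_{\Ho}.
\end{equation}
The next lemma adapts the virial argument at the self-similar scale of Merle and Rapha\"el \cite{MR}. It does not need finite mass.

\begin{lem} \label{lem:liminf}
If $T_+=\infty$, then $\liminf_{t\to\infty}\|f(t)\|_{\Ho}<\infty$.
\end{lem}

\begin{proof}
Take a smooth compactly supported $a\geq0$ with $a=r^2$ on $[0,2]$ and $a''\leq2$. Put
\[
V_R(t)=R^2\int a(r/R)|f|^2\,dr,\qquad\mu_R(t)=R^{-2}\int_R^{2R}|f|^2\,dr\leq R^{-4}V_R(t).
\]
The identity \eqref{mor} holds for $\zeta=Ra'(r/R)$. Indeed, a cutoff at $r\sim\rho$ produces errors bounded by a multiple of $\int_{r\sim\rho}|f_r|^2+|f/r|^2$, which tends to zero. Since $\|f_r\|^2-\int\bar fF(f)=(k+2)E-\frac k2\|f_r\|^2$, we get
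\[
V_R''\leq8(k+2)E-4k\|f_r\|^2+C\int_R^\infty\bar fF(f)\,dr+C\sup_{R'\geq R}\mu_{R'}.
\]
Suppose that $\mu_R(t)\leq\mu\leq1$ for all $R\geq R_0$, and let $\beta_R=\|f_r\|_{L^2(R,2R)}$. On $[R,2R]$ we have $|f|^2/r\lesssim\mu^{1/2}(1+\beta_R)$, so
\[
\int_R^{2R}\bar fF(f)\,dr\lesssim\mu^{k/4}(1+\beta_R)^{k/2}\mu_R\lesssim\mu^{k/4}(\mu_R+\beta_R^2).
\]
We sum over dyadic scales and fix $\mu=\mu(k)$ small. Under the above assumption, it follows that $V_R''\leq C_0-2k\|f_r\|^2$ for $R\geq R_0$, with $C_0=C(1+|E|)$.

Now let $T$ be large and $R_0^2=AT$, where $C_0/A^2\leq\mu/4$. Since $V_R(0)=o(R^4)$ and $V_R'(0)=o(R^2)$ as $R\to\infty$, integrating twice improves the assumption to $\mu_R(t)\leq\mu/2$, as long as $t\leq T$. By continuity, it holds on all of $[0,T]$. Then $V_{R_0}(T)\geq0$ gives $2k\int_0^T(T-t)\|f_r\|^2dt\leq C_0T^2$ for all large $T$, which proves the lemma.
\end{proof}


\section{Proof of Theorems \ref{thrm:main} and \ref{thrm:resolution}} \label{Section:3}

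\subsection{The Main Road Map} \label{Subsection:3.1}

We state three intermediate results and deduce both theorems from them. The first is the key inequality, proved in Section \ref{Section:4}.

\begin{prop} \label{prop:key}
For every $\epsilon>0$, there are $k_\epsilon>0$ and $C_\epsilon$ such that the following holds for $0<k\leq k_\epsilon$. If $v$ is admissible with error $e$ and $(1+r^{-1/2}|v|)^k\leq\Lambda$, then
\[
\big\|(1+r^{-1/2}|v|)^kv_t\big\|\leq\epsilon\big(\|v_t\|+\|rv_{tr}\|\big)+C_\epsilon\Lambda^7\|e\|.
\]
\end{prop}

Let $f$ be a solution on $J=[t_1,t_2]$. We extend it to $\R$ by the free flow on both sides and keep the name $f$, so that
\begin{equation} \label{ext}
if_t+f_{rr}+G=0,\qquad G=\one_JF(f).
\end{equation}
We set
\[
M_0=\|f(t_1)\|_{\Ho}+\|f(t_2)\|_{\Ho},\qquad M=\sup_{t\in J}\|f(t)\|_{\Ho},\qquad\Lambda=(1+M)^k.
\]
The following spacetime bound is proved in Subsection \ref{Subsection:3.2}. It matters that $M$ enters only through the small power $\Lambda$.

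\begin{prop} \label{prop:X}
There is an absolute constant $k_0\in(0,1/28]$ such that $\|f\|_X\lesssim\Lambda^{12}M_0$ whenever $0<k\leq k_0$.
\end{prop}

We take $b_0=2-k_0/2$ and assume $k\leq k_0$ for the rest of this subsection.

If $f$ is bounded in $\Ho$ on $[0,T_+)$, we also allow $J$ to be the closure of $[0,T_+)$ in $\R$. When $T_+<\infty$, the weak limit $f(T_+)$ exists because $f_t\in L^\infty_t\dot H^{-1}$, and we use it to define the free extension. The extensions from $[0,t_2]$ converge pointwise to this one as $t_2\to T_+$, and they are bounded by $Mr^{1/2}$. Hence \eqref{ext} still holds, and $\|f\|_X<\infty$ by weak lower semicontinuity. The next lemma covers both kinds of intervals and is proved in Subsection \ref{Subsection:3.3}.

\begin{lem} \label{lem:split}
Let $A$ be a bound for $\|f\|_X$ and for the $\Ho$ norms of $f$ at the finite endpoints of $J$. Then $f=v+z$, where $z$ and $g:=v_{rr}+F(v)$ have the following properties.
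\begin{itemize}
\item[(i)] $z\in C(\R,\Ho)$, and $S(-t)z(t)$ converges in $\Ho$ as $t\to\infty$.
\item[(ii)] $\|g\|_{L^2(J\times(0,\infty))}+\sup_{t\in J}\|rg(t)\|\lesssim\Lambda^2A$ and $\sup_{t\in J}\|z(t)/r\|\lesssim A$.
\item[(iii)] $rg\in C(J,L^2)$. If $J$ is unbounded, then $\|rg(t)\|+\|z(t)/r\|\to0$ as $t\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thrm:main}]
Apply Lemma \ref{lem:split} with $A=C\Lambda^{12}M_0$, and put $A'=\Lambda^2A$. Fix $t\in J$. By \eqref{lip}, the function $\tilde g=v_{rr}+F(f)$ satisfies $\|r\tilde g\|\lesssim A'$. Let $\Pi=\int\bar fF(f)\,dr$. Pairing $\tilde g$ with $f$ and with $v=f-z$ gives, respectively,
\[
\Pi\leq\frac12\|v_r\|^2+\frac12\|f_r\|^2+CA'M,\qquad\|v_r\|^2\leq\Pi+CA'(M+A').
\]
Therefore $\Pi\leq\|f_r\|^2+CA'(M+A')$, and
\[
M_0^2\geq E=\frac12\|f_r\|^2-\frac{\Pi}{k+2}\geq\frac{k}{2(k+2)}\|f_r\|^2-CA'(M+A').
\]
Taking the supremum over $t$, we find $M\lesssim k^{-1}A'\lesssim k^{-1}(1+M)^{14k}M_0$. Since $14k\leq1/2$, this gives $M\leq C_k(M_0+M_0^2)$. Proposition \ref{prop:X} then gives $\|f\|_X\leq C_k(M_0+M_0^2)$. By Plancherel's theorem, the triple integral in the statement is $O(\|r^{-2}\min(q,1)\hat f\|^2)=O(\|f\|_X^2)$.
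\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:resolution}]
In this proof, constants may depend on $k$ and on the solution. If $\|f(t)\|_{\Ho}\to\infty$, then $T_+<\infty$ by Lemma \ref{lem:liminf}, and we are in case (iv). Otherwise $f(t_n)$ is bounded along a sequence $t_n\to T_+$. Theorem \ref{thrm:main} on $[0,t_n]$ shows that $f$ is bounded on $[0,T_+)$. We apply Lemma \ref{lem:split} to the closure of this interval.

\emph{Step 1: decomposition into bubbles.}
If $T_+=\infty$, put $w=v$ and $\ell(t)=\sqrt t$. Then $f(t)=S(t)f_++w(t)+o(1)$, where $f_+=\lim S(-t)z(t)$. If $T_+<\infty$, put $w=v-v(T_+)$ and $\ell(t)=\sqrt{T_+-t}$. Then $w(t)\rightharpoonup0$ and $f(t)=f(T_+)+w(t)+o(1)$. In both cases, Lemma \ref{lem:split}(iii) and \eqref{BL} give
\[
w_{rr}(t)+F(w(t))\to0\quad\text{in }\dot H^{-1}\text{ as }t\to T_+.
\]
Thus Lemma \ref{lem:PS} applies along every sequence $t_n\to T_+$. The bounded continuous function $\|w(t)\|_{\Ho}^2/\|Q\|_{\Ho}^2$ has only integer limit points, so it converges. Hence the number $m$ of bubbles is the same along all sequences.

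\emph{Step 2: every bubble scale $\lambda_n$ is $o(\ell(t_n))$.}
Suppose that $\ell(t_n)\lesssim\lambda_n$ along a subsequence. If $T_+=\infty$, then $\lambda_n\to\infty$, and we put $t_*=0$. If $T_+<\infty$, we may assume that $\lambda_n$ tends to $0$ or $\infty$, because $w(t_n)\rightharpoonup0$; we then put $t_*=T_+$. In both cases $\|f(t_n)-w(t_n)\|_{L^2(0,\lambda_n)}=o(\lambda_n)$. For any fixed $a>1$, \eqref{mass} gives
\[
c\lambda_n\leq\|\chi_{a\lambda_n}f(t_n)\|\leq\|\chi_{a\lambda_n}f(t_*)\|+\frac{C\ell(t_n)^2}{a\lambda_n}\leq o(\lambda_n)+\frac{C\lambda_n}{a}.
\]
This is a contradiction for large $a$.

\emph{Step 3: $m\leq1$.}
Suppose that $m\geq2$, and consider $\psi=r^{-1/2}v(t_n)$. Its modulus is bounded below at $r=\lambda_{1,n}$ and $r=\lambda_{2,n}$, and it tends to zero at their geometric mean. So $|\psi|$ has an interior minimum at some $R\in(\lambda_{1,n},\lambda_{2,n})$, where $|\psi|=o(1)$ and $\Re(\bar\psi\psi_s)=0$. At this point,
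\[
|\cJ|=|\psi||\psi_s|,\qquad\cH=|\psi_s|^2-\Big(\frac14-o(1)\Big)|\psi|^2,
\]
and hence $\cE(R)\lesssim|\cH(R)|+|\cJ(R)|$. Now \eqref{ode2} gives $\sqrt{\cE(R)/R}\lesssim\Gamma(R)$. By the second inequality in \eqref{ode1},
\[
c\leq\sqrt{\cE(\lambda_{2,n})}\lesssim\lambda_{2,n}^{1/2}\,\Gamma(\lambda_{2,n})\leq\lambda_{2,n}\|g(t_n)\|.
\]
The sequence $t_n$ was arbitrary, so Step 2 implies $\ell(t)\|g(t)\|\to\infty$. As $\ell^{-2}$ is not integrable near $T_+$, this contradicts Lemma \ref{lem:split}(ii).

If $m=0$, then $T_+=\infty$ by Theorem \ref{thrm:lwp}, and (i) holds. If $m=1$, the distance from $w(t)$ to the set of bubbles tends to zero. Choosing almost minimizing parameters $\theta(t)$ and $\lambda(t)$ and using Step 2, we obtain (ii) or (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:X}} \label{Subsection:3.2}

Fix an even function $p\in C_c^\infty(-2,2)$ with $0\leq p\leq1$ and $p=1$ on $[-1,1]$. For $N\geq1$, let $y=q/N^2$, and let $P_N$ be the Fourier multiplier $p(y)$. For fixed $r$, it is a mollification in time at the scale $r^2/N^2$. We begin with an estimate of the nonlinearity.

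\begin{lem} \label{lem:nonlinear}
Let $f$ be any continuous function with $(1+r^{-1/2}|f|)^k\leq\Lambda$ and $\|f\|_X<\infty$. Put $v=P_Nf$ and
\[
\sS=\big\|(1+r^{-1/2}|v|)^kv_t\big\|,\qquad\sH=N^2\big\|r^{-2}y^{2/3}\hat f\big\|_{L^2(y\geq1)}.
\]
Then for every interval $J$, with finite endpoints $t_i$, the function $G=\one_JF(f)$ satisfies
\[
\sF:=N^2\big\|\min(y,y^{1/3})\hat G\big\|\lesssim\sS+\Lambda^2\sH+N\Lambda\sum_i\|f(t_i)/r\|.
\]
\end{lem}

\begin{proof}
Note that $(1+r^{-1/2}|v|)^k\lesssim\Lambda$. Fix $r$, so that all norms in this proof are taken in $t$ or $\tau$. Put $T=r^2/N^2$, $z=f-v$, and $\mathsf h=\|y^{2/3}\hat f\|_{L^2(y\geq1)}$. Since $2/3>1/2$,
\begin{equation} \label{z}
\|z\|+T^{1/3}\|z\|_{\dot H^{1/3}}+T^{1/2}\|\hat z\|_{L^1}\lesssim\mathsf h.
\end{equation}
Write $G=\one_JF(v)+\one_J\cR$, where $\cR=F(f)-F(v)$.

The time derivative of $\one_JF(v)$ is $\one_J\partial_tF(v)$ plus point masses at the $t_i$, and $\int\min(y,y^{1/3})^2\tau^{-2}d\tau\sim T$. Hence the contribution of $\one_JF(v)$ is bounded by
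\[
N^2T\|\partial_tF(v)\|+N^2T^{1/2}\sum_i|F(v)(t_i)|\lesssim\big\|(1+r^{-1/2}|v|)^kv_t\big\|+\frac{\Lambda\mathsf h}{T}+N\Lambda\sum_i\frac{|f(t_i)|}{r}.
\]
For the other part, \eqref{lip} gives both $\|\cR\|\lesssim\Lambda r^{-2}\|z\|$ and $\|\delta_h\cR\|\lesssim\Lambda r^{-2}(\|\delta_hz\|+|h|\|v_t\|)$. Together they imply
\[
\|\delta_h\cR\|^2\lesssim\Lambda^2r^{-4}\big(\|\delta_hz\|^2+|h|\|z\|\|v_t\|\big).
\]
We use this for $|h|\leq T$, and the bound for $\|\cR\|$ for $|h|>T$. As $\one_J$ is bounded on $\dot H^{1/3}$, the contribution of $\one_J\cR$ is bounded by
\[
N^2T^{1/3}\|\cR\|_{\dot H^{1/3}}\lesssim\frac\Lambda T\Big(\mathsf h+(T\mathsf h\|v_t\|)^{1/2}\Big)\lesssim\frac{\Lambda^2\mathsf h}{T}+\|v_t\|.
\]
We finish by taking the $L^2$ norm in $r$, since $\|\mathsf h/T\|_{L^2_r}=\sH$.
\end{proof}

We now prove the proposition. By Theorem \ref{thrm:lwp}, Lemma \ref{lem:linear} applies to \eqref{ext}. It gives $\|f\|_{Z^{2/3}}<\infty$, and we have $\|f_\pm\|_{\Ho}\leq M_0$.

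\emph{Step 1: removal of the free evolution.}
Let $\beta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
f^\flat=\Big[\beta\Big(\frac{t-t_2}{r^2}\Big)+\beta\Big(\frac{t_1-t}{r^2}\Big)\Big]f,\qquad\tilde f=f-f^\flat.
\]
Each term of $f^\flat$ involves only a free wave with norm at most $M_0$. For bounded continuous functions of one variable, $\|\beta g\|_{\dot H^{2/3}}\lesssim\|g\|_{\dot H^{2/3}}+|g(0)|$. This follows from the difference formula, the bound $\int|\delta_h\beta(t)|^2|h|^{-7/3}dh\lesssim\langle t\rangle^{-4/3}$, and Hardy's inequality $\||t|^{-2/3}(g-g(0))\|\lesssim\|g\|_{\dot H^{2/3}}$. Rescaling it for each $r$, and using \eqref{free} and Lemma \ref{lem:linear}(iv), we get
\begin{equation} \label{flat}
\|f^\flat\|_{Z^{2/3}}+\|if^\flat_t+f^\flat_{rr}\|\lesssim M_0.
\end{equation}
Outside $J$, the function $\tilde f$ is supported in the regions $|t-t_i|\leq2r^2$. So Lemma \ref{lem:linear}(iv) also shows that $\tilde f$ almost solves the nonlinear equation on all of $\HH$:
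\begin{equation} \label{etilde}
\tilde e:=i\tilde f_t+\tilde f_{rr}+F(\tilde f),\qquad\|\tilde e\|\lesssim\Lambda M_0.
\end{equation}
Let $v=P_N\tilde f$, and let $\sS$, $\sH$, $\sF$ be the quantities of Lemma \ref{lem:nonlinear} for $\tilde f$. They are finite, and $\one_JF(\tilde f)=G$. Thus
\begin{equation} \label{FX}
\sF\lesssim\sS+\Lambda^2\sH+N\Lambda M_0,\qquad\|f\|_X\lesssim\sS+\sH+M_0.
\end{equation}

\emph{Step 2: gain of regularity.}
We estimate
\[
\sA:=\big\|r\tau\,\partial_r\hat{\tilde f}\big\|_{L^2(y\leq2)}+N\sH.
\]
On a dyadic interval in $r$, we have the elementary inequality
\begin{equation} \label{elem}
\|rh'\|\lesssim\|h\|+\|r^2h''\|.
\end{equation}
Together with \eqref{flat}, it shows that $f^\flat$ contributes $O(N^3M_0)$ to $\sA$. The contribution of $f$ is at most a multiple of
\[
\big\|\omega\,(|\hat f_r|+\kappa|\hat f|)\big\|,\qquad\omega:=N^2r^{-1}\min(y,y^{1/6})\leq r|\tau|.
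\]
We insert the three terms of Lemma \ref{lem:linear}(iii). Let $r_0=N/\kappa$, so that $y=(r/r_0)^2$ and $\int\omega^2dr\sim N^4/r_0$. The first term contributes $O(N^{3/2}M_0)$, and the third contributes $O(\|f\|_X)$. For the second, Hardy's inequality and the Cauchy--Schwarz inequality give, for each $\tau$,
\begin{align*}
\int_0^\infty\omega^2\Big(\int_{r/2}^\infty|\hat G|\Big)^2dr
&\lesssim\tau^2\int_0^{r_0}r^4|\hat G|^2dr+\frac{N^4}{r_0}\Big(\int_{r_0/2}^\infty|\hat G|\Big)^2\\
&\lesssim N^4\int_0^\infty\min(y,y^{1/3})^2|\hat G|^2dr.
\end{align*}
So the second term contributes $O(\sF)$. By \eqref{FX}, we have $\sA\lesssim\sS+\Lambda^2\sH+N^3M_0$ when $N\geq\Lambda$. Since $\sH\leq\sA/N$, it follows that
\begin{equation} \label{A}
\|rv_{tr}\|\lesssim\sA\lesssim\sS+N^3M_0\qquad\text{if }N\geq C\Lambda^2.
\end{equation}

\emph{Step 3: the error of $v$.}
We have
\[
e=iv_t+v_{rr}+F(v)=P_N\tilde e+[\partial_r^2,P_N]\tilde f+(1-P_N)F(v)-P_N\big(F(\tilde f)-F(v)\big).
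\]
The transform of the commutator is supported in $1\leq y\leq2$ and is $O(r^{-1}|\partial_r\hat{\tilde f}|+r^{-2}|\hat{\tilde f}|)$ there, so its norm is $O(N^{-2}\sA)$. The third term has norm $O(N^{-2}\|r^2\partial_tF(v)\|)=O(N^{-2}\sS)$. The last has norm $O(\Lambda N^{-2}\sH)$ by \eqref{lip}. Hence, by \eqref{etilde} and \eqref{A},
\[
\|e\|\lesssim\Lambda M_0+N^{-2}(\sS+N^3M_0).
\]
Both $v_r$ and $v/r$ are sums of time convolutions of $\tilde f_r,\tilde f/r\in L^\infty_tL^2_r$ with Schwartz kernels at the scale $r^2/N^2$. They are therefore square integrable on bounded sets, and $v$ is admissible.

Proposition \ref{prop:key} now gives
\[
\sS\leq C\big(\epsilon+C_\epsilon\Lambda^7N^{-2}\big)(\sS+N^3M_0)+CC_\epsilon\Lambda^8M_0
\]
with an absolute constant $C$. Fix $\epsilon=1/(4C)$ and $k_0=\min(k_\epsilon,1/28)$, and let $N$ be a large absolute multiple of $\Lambda^4$. Then $\sS\lesssim\Lambda^{12}M_0$. The proposition follows from \eqref{FX} and \eqref{A}. \qed

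\subsection{Proof of Lemma \ref{lem:split}} \label{Subsection:3.3}

Take $v=P_1f$, $z=f-v$, and $\mathcal C=[\partial_r^2,P_1]f$. Then $\|v_t\|+\|r^{-2}z\|+\|z\|_{Z^{2/3}}\lesssim A$. Lemma \ref{lem:nonlinear} with $N=1$ gives $\|\min(q,q^{1/3})\hat G\|\lesssim\Lambda^2A$. The transform of $\mathcal C$ is supported in $1\leq q\leq2$, where we use \eqref{elem} and $\hat f_{rr}=-\tau\hat f-\hat G$. We conclude that $\mathcal C$ and $(1-P_1)G$ are $O(\Lambda^2A)$ in both $L^2$ and $Y^{1/3}$. Since
\[
iz_t+z_{rr}+(1-P_1)G+\mathcal C=0,
\]
part (i) follows from Lemma \ref{lem:linear}(i).

With $\cR=F(f)-F(v)$, we have on $J$
\begin{equation} \label{g}
g=-iv_t+\mathcal C+(1-P_1)G-\cR.
\end{equation}
This gives the spacetime bound in (ii). For almost every $r$, each term on the right is continuous in $t\in J$. We claim that
\begin{equation} \label{dom}
\Big\|\sup_{t\in J}|z|/r\Big\|_{L^2_r}\lesssim A,\qquad\Big\|\sup_{t\in J}r|g|\Big\|_{L^2_r}\lesssim\Lambda^2A,
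\end{equation}
and that $z(t,r)$ and $g(t,r)$ tend to zero as $t\to\infty$ when $J$ is unbounded.

For $z$, and hence for $\cR$, this follows from \eqref{z} and the Riemann--Lebesgue lemma. The functions $v_t$ and $\mathcal C$ have spectrum in $|\tau|\leq2/r^2$. So they vanish at infinity, and they obey Bernstein's inequality $r\|\cdot\|_{L^\infty_t}\lesssim\|\cdot\|_{L^2_t}$. In the remaining term, write $G=\one_JF(v)+\one_J\cR$. The second part is handled like $\cR$, because $P_1$ is a convolution with a kernel of bounded $L^1$ norm. For the first part, we use $(1-P_1)h=\varkappa(\cdot/r^2)*\partial_th$, where $\varkappa$ is a fixed bounded and rapidly decaying function. This gives
\[
r\big|(1-P_1)(\one_JF(v))\big|\lesssim\Lambda\|v_t(\cdot,r)\|_{L^2_t}+\Lambda\sum_i|v(t_i,r)|/r,
\]
as well as the decay as $t\to\infty$. The claim is proved.

By \eqref{dom}, both sides of \eqref{g} are weakly continuous in time, so \eqref{g} holds for every $t\in J$. The rest of (ii) follows from \eqref{dom}, and (iii) follows by dominated convergence. \qed


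\section{Proof of Proposition \ref{prop:key}} \label{Section:4}

We obtain the proposition by averaging a local statement over translations in time and dilations. For an admissible function $v$, put
\[
d=\|v_t\|_{L^2(B)},\qquad D=\|v_t\|_\Theta+\|rv_{tr}\|_\Theta,\qquad\eta=\|e\|_\Theta,\qquad L=\sup_B\,(1+r^{-1/2}|v|)^k.
\]

\begin{lem} \label{lem:local}
For every $\epsilon>0$, there are $k_\epsilon,\eta_\epsilon>0$ such that $Ld\leq\epsilon D$ whenever $0<k\leq k_\epsilon$ and $L^6\eta\leq\eta_\epsilon D$.
\end{lem}

If $L^6\eta>\eta_\epsilon D$, then $Ld\lesssim LD\leq\eta_\epsilon^{-1}L^7\eta$. So the lemma gives $Ld\leq\epsilon D+C_\epsilon\Lambda^7\eta$ in all cases. We apply this to $\lambda^{-1/2}v(t_0+\lambda^2t,\lambda r)$, square, and integrate against $\lambda^{-3}dt_0\,d\lambda$. Each of the functions $h=v_t,\,rv_{tr},\,e$ is transformed into $h_{t_0,\lambda}=\lambda^{3/2}h(t_0+\lambda^2t,\lambda r)$, and for any weight $\omega\geq0$,
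\[
\iint\|\omega^{1/2}h_{t_0,\lambda}\|^2\,\frac{dt_0\,d\lambda}{\lambda^3}=\|h\|^2\iint\omega\,\frac{dt\,dr}{r}.
\]
The last integral is positive and finite for $\omega=\one_B$ and for $\omega=\Theta$. This proves Proposition \ref{prop:key}, after replacing $\epsilon$ by a constant multiple.

The proof of Lemma \ref{lem:local} uses a Liouville theorem for the linear equation
\begin{equation} \label{lin}
iw_t+w_{rr}+\gamma r^{-2}w=0\quad\text{on }\HH,\qquad0\leq\gamma\leq1,
\end{equation}
with no boundary condition at $r=0$. Let $\nu^2=1/4-\gamma$, so that $\nu$ is either in $[0,1/2]$ or purely imaginary. For $\mu=\pm\nu$, the Wronskian of $w$ with the stationary solution $r^{1/2+\mu}$ is
\begin{equation} \label{wr}
\cW_\mu[w]=r^{1/2+\mu}w_r-\Big(\frac12+\mu\Big)r^{-1/2+\mu}w,\qquad\text{and}\qquad\partial_r\cW_\mu[w]=-ir^{1/2+\mu}w_t.
\end{equation}
If $\|w\|_\Theta<\infty$, then
\begin{equation} \label{L1}
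\int_0^1\big\|\langle t\rangle^{-3/4}w(\cdot,r)\big\|_{L^2_t}\,dr<\infty,
\end{equation}
so $\cW_\mu[w]$ has a limit $\cW_\mu^0[w]\in\mathcal S'(\R)$ as $r\to0$.

\begin{lem} \label{lem:liouville}
Let $w$ solve \eqref{lin} with $\|w\|_\Theta+\|rw_r\|_\Theta<\infty$.
\begin{itemize}
\item[(i)] Both $\cW_\nu^0[w]$ and $\cW_{-\nu}^0[w]$ have spectrum in $(-\infty,0]$.
\item[(ii)] If one of them has spectrum in $\{0\}$, then $w=0$.
\end{itemize}
\end{lem}

\subsection{Proof of Lemma \ref{lem:local}} \label{Subsection:4.1}

Suppose that the lemma fails. Then there are $k_j\to0$ and admissible functions $v_j$ with
\begin{equation} \label{contra}
L_jd_j>\epsilon D_j>0,\qquad L_j^6\eta_j=o(D_j).
\end{equation}
We pass to subsequences freely. By \eqref{ode3}, \eqref{Gamma}, and the Sobolev embedding in each variable,
\begin{equation} \label{sup}
\sup_B|v_j|^2\lesssim\sup_{1\leq r\leq2}\int_{-1}^1\big(\cE_j+|\partial_tv_j|^2\big)\,dt\lesssim1+D_j^2.
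\end{equation}
We will also use the inequality
\begin{equation} \label{interp}
\|h\|_{L^2(1,2)}^2\lesssim\|h\|_{H^1(1,2)}\|h\|_{H^{-1}(1,2)}.
\end{equation}

\emph{Step 1: $D_j$ is bounded.}
Suppose that $D_j\to\infty$, and drop the index. By \eqref{sup}, $L\lesssim D^k$. We apply \eqref{interp} to $v_t=i(v_{rr}+F(v)-e)$ and then use Lemma \ref{lem:morawetz}:
\[
L^2d^2\lesssim L^3D\big(\|v\|_{L^2(B)}+\|v_r\|_{L^2(B)}+\eta\big)\lesssim L^3D\big(\rho^{-1/2}+\rho^{1/4}D+\rho^{-1/4}\eta\big).
\]
With $\rho=\vartheta L^{-12}$ for a fixed $\vartheta\in(0,1/2)$, this becomes
\[
\Big(\frac{Ld}{D}\Big)^2\lesssim\vartheta^{-1/2}D^{9k-1}+\vartheta^{1/4}+\vartheta^{-1/4}\frac{L^6\eta}{D}=\vartheta^{1/4}+o(1).
\]
For small $\vartheta$, this contradicts \eqref{contra}. So $D_j$ is bounded, and $L_j\to1$ by \eqref{sup}.

\emph{Step 2: passage to the limit.}
Define
\[
a_j^2=D_j^2+\int_{-1}^1\cE_j(t,1)\,dt,\qquad U_j=\frac{v_j}{a_j},\qquad w_j=\frac{\partial_tv_j}{D_j}.
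\]
The sequence $a_j$ is bounded, so we may assume that $a_j^{k_j}\to\gamma\in[0,1]$ and $D_j/a_j\to\beta\in[0,1]$. Below, ``loc'' refers to compact subsets of $\HH$.

By \eqref{ode1}, $\int_{-1}^1(|U_j|^2+|\partial_rU_j|^2)\,dt$ is bounded locally uniformly in $r>0$. Also $\partial_tU_j=(D_j/a_j)w_j$ is bounded in $(L^2_tH^1_r)_{\rm loc}$. Hence $U_j$ is bounded in $(H^1_tH^1_r)_{\rm loc}$ and, by the equation, in $(L^2_tH^2_r)_{\rm loc}$. It follows that $U_j\to U$ locally uniformly and in $(L^2_tC^1_r)_{\rm loc}$. Moreover,
\[
a_j^{-1}F(v_j)=a_j^{k_j}r^{-2}|r^{-1/2}U_j|^{k_j}U_j\to\gamma r^{-2}U,
\]
so $U$ solves \eqref{lin}.

We may also assume that $w_j\rightharpoonup w$ in $(L^2_tH^1_r)_{\rm loc}$. Then $\|w\|_\Theta+\|rw_r\|_\Theta\leq1$ and $U_t=\beta w$. Up to an error tending to zero in $L^2_{\rm loc}$, $w_j$ equals $iD_j^{-1}(\partial_r^2v_j+F(v_j))$, whose time derivative is bounded in $(L^2_tH^{-1}_r)_{\rm loc}$. By the Aubin--Lions lemma and \eqref{interp}, $w_j\to w$ in $L^2(B)$. Thus \eqref{contra} gives
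\begin{equation} \label{nonzero}
w\neq0.
\end{equation}

\emph{Step 3: the boundary conditions.}
For every bounded interval $I$ and $0<r\leq1$, the estimates \eqref{ode2} with $R=1$ and \eqref{Gamma} give
\begin{equation} \label{flux}
\int_I\big(|\cH_j(t,r)|+|\cJ_j(t,r)|\big)\,dt\leq C_I\,a_jD_j\,r^{1/4}.
\end{equation}
Let $\Psi=r^{-1/2}U$. For each $r$, the functions $a_j^{-2}\cH_j$ and $a_j^{-2}\cJ_j$ converge in $L^1(I)$ to
\[
\cH_\infty=|\Psi_s|^2-\nu^2|\Psi|^2,\qquad\cJ_\infty=\Im(\bar\Psi\Psi_s).
\]
By \eqref{flux}, both limits are $O(\beta r^{1/4})$ in $L^1(I)$. Since $\cW_\mu[U]=r^\mu(\Psi_s-\mu\Psi)$, we have the identities
\begin{equation} \label{factor}
\begin{aligned}
\cW_\nu[U]\,\overline{\cW_{-\nu}[U]}&=\cH_\infty+2i\nu\cJ_\infty&&\text{if }\gamma\leq1/4,\\
|\cW_\nu[U]|^2+|\cW_{-\nu}[U]|^2&=2\cH_\infty&&\text{if }\gamma>1/4.
\end{aligned}
\end{equation}

\emph{Step 4: the case $\beta>0$.}
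Here $w=U_t/\beta$ solves \eqref{lin}. For almost every $r$, the functions $U(\cdot,r)$ and $U_r(\cdot,r)$ grow at most polynomially, since their time derivatives are $\beta w$ and $\beta w_r$. By \eqref{wr} and \eqref{L1}, $\cW_{\pm\nu}[U]$ converges as $r\to0$ to a function $B_\pm$ in a polynomially weighted $L^2(\R)$ space. We have $B_\pm'=\beta\cW_{\pm\nu}^0[w]$, so $B_\pm$ has spectrum in $(-\infty,0]$ by Lemma \ref{lem:liouville}(i).

By Step 3, $B_+\overline{B_-}=0$ almost everywhere. So one of the two functions vanishes on a set of positive measure. Multiply it by a nonzero Schwartz function with spectrum in $[-1,0]$, whose zeros are isolated. The product is in $L^2(\R)$ and has spectrum in a half-line, so it is the boundary value of a function in the Hardy space $H^2$. Such a function cannot vanish on a set of positive measure unless it is zero; see \cite[Chapter 11]{Duren}. Hence $B_+=0$ or $B_-=0$. Lemma \ref{lem:liouville}(ii) gives $w=0$, contrary to \eqref{nonzero}.

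\emph{Step 5: the case $\beta=0$.}
Now $U$ is stationary, and it is nonzero because $a_j^{-2}\int_{-1}^1\cE_j(t,1)\,dt\to1$. The Wronskians $\cW_{\pm\nu}[U]$ are constants, and $\cH_\infty=\cJ_\infty=0$. By \eqref{factor}, $\gamma\leq1/4$ and one of the Wronskians vanishes. After a constant phase rotation, we therefore have $U=c\,r^{1/2+\mu}$, with $c>0$ and $\mu=\pm\nu$ real.

Since $U$ has no zeros,
\[
D_j^{-1}\partial_tF(v_j)=a_j^{k_j}r^{-2}|r^{-1/2}U_j|^{k_j}\big(w_j+O(k_j|w_j|)\big)\rightharpoonup\gamma r^{-2}w.
\]
Differentiating the equation for $v_j$ in time, we see that $w$ solves \eqref{lin}. We next linearize the mass flux. In the sense of distributions on $\HH$,
\[
\frac{\partial_t\cJ_j}{a_jD_j}=\Im\big(\bar w_j\,\partial_rU_j+\bar U_j\,\partial_rw_j\big)\to c\,\Im\cW_\mu[w].
\]
By \eqref{flux}, $|\langle\Im\cW_\mu[w](\cdot,r),\varphi\rangle|\leq C_\varphi r^{1/4}$ for every $\varphi\in C_c^\infty(\R)$. Hence $\cW_\mu^0[w]$ is real, and its spectrum is symmetric about the origin. By Lemma \ref{lem:liouville}(i), the spectrum lies in $\{0\}$. Part (ii) gives $w=0$, again contrary to \eqref{nonzero}. \qed

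\subsection{Proof of Lemma \ref{lem:liouville}} \label{Subsection:4.2}

By \eqref{lin}, the map $r\mapsto w(\cdot,r)$ is smooth with values in $\mathcal S'(\R)$, and
\[
\hat w_{rr}+(\tau+\gamma r^{-2})\hat w=0.
\]
Work on one of the half-lines $\pm\tau>0$, and let $\mathcal Y$ solve $\mathcal Y''(x)+(\pm1+\gamma x^{-2})\mathcal Y(x)=0$. The Wronskian of $\hat w$ and $\mathcal Y(\kappa r)$ is a distribution in $\tau$ which does not depend on $r$. We claim that it vanishes whenever $\mathcal Y$ and $\mathcal Y'$ are bounded at infinity.

Let $\varphi$ be a test function on this half-line, and put $\Xi(t,r)=\int\varphi(\tau)\mathcal Y(\kappa r)e^{it\tau}d\tau$. We must show that the constant $I=\int(w_r\Xi-w\Xi_r)\,dt$ is zero. By Plancherel's theorem, $\|\Xi\|_{L^2_t}+r^{-1}\|t\,\Xi\|_{L^2_t}$ is bounded for large $r$. Average $I$ against a smooth bump function on $[R,2R]$, and integrate the second term by parts in $r$. With constants depending on $\varphi$, $\mathcal Y$, and $w$, we get
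\[
|I|\lesssim R^{-1/2}\bigg(\int_R^{2R}\!\!\int_\R\frac{|w_r|^2+R^{-2}|w|^2}{(1+|t|/R^2)^{3/2}}\,dt\,dr\bigg)^{1/2}\lesssim R^{-1/4},
\]
since $r^2\Theta\sim R^{-1/2}(1+|t|/R^2)^{-3/2}$ for $r\sim R$. Letting $R\to\infty$ proves the claim.

For $\tau>0$, every solution $\mathcal Y$ is bounded at infinity together with its derivative. Hence $\hat w=0$ there, which proves (i).

For $\tau<0$, we take $\mathcal Y(x)=\sqrt x\,K_\nu(x)$, where $K_\nu=K_{-\nu}$ is the modified Bessel function. The claim gives $\hat w=c(\tau)\sqrt r\,K_\nu(\kappa r)$ for a distribution $c$ on $(-\infty,0)$. Recall that $xK_\mu'-\mu K_\mu=-xK_{\mu+1}$. Since $\Re\mu+1>0$, the expansion of $K_{\mu+1}$ at zero yields
\[
\widehat{\cW_\mu[w]}=-c(\tau)\,\kappa\,r^{\mu+1}K_{\mu+1}(\kappa r)\longrightarrow c_\mu\kappa^{-\mu}c(\tau)\qquad(r\to0)
\]
with a constant $c_\mu\neq0$. The factor multiplying $c(\tau)$ converges in $C^\infty_{\rm loc}(-\infty,0)$, so the limit holds in the sense of distributions. The hypothesis of (ii) therefore forces $c=0$.

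It follows that $w$ is a polynomial in $t$. As $\|w\|_\Theta<\infty$, it does not depend on $t$. It is thus a combination of $r^{1/2\pm\nu}$, or of $r^{1/2}$ and $r^{1/2}\log r$ if $\nu=0$. If $w\neq0$, then $|w|+r|w_r|$ is bounded below for $r\geq1$, because $|\Re\nu|\leq1/2$. But $\int\Theta\,dt\sim r^{-1/2}$ for $r\geq1$, which is not integrable in $r$. So $w=0$. This proves Lemma \ref{lem:liouville} and completes the proof of Theorems \ref{thrm:main} and \ref{thrm:resolution}. \qed


\end{document}
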